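\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dimH}{\dim_{\rm H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}

\title{Interior of Sums of Self-Similar Sets and Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Simon and Taylor proved that the sum of a curved $\mathcal C^2$ arc and a generalized product of two Cantor sets has non-empty interior if the product of their thicknesses exceeds one. For large classes of self-similar sets we replace this hypothesis by the sharp condition that the Hausdorff dimension exceed one, and we allow any regular $\mathcal C^1$ arc other than a line segment. The result covers all homothetic self-similar sets in the plane, all squares $A\times A$ of self-similar sets, and an open dense set of products of affine Cantor sets.
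The main step is to show that almost every projection of a suitable self-similar measure has a H\"older continuous density.
It follows that the pinned distance sets of these sets contain intervals, for every pin, and that $A\cdot A$ contains an interval whenever $A$ is self-similar and $\dimH A>\frac12$. We also prove Palis' conjecture on sums of Cantor sets in the space of affine Cantor sets with any fixed number of full branches.
\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\R^2$ and let $\Gamma$ be a curve. The sum $E+\Gamma$ is the union of the translates of $\Gamma$ by the points of $E$, and we ask when this union contains an open set.

If $\Gamma$ has non-vanishing curvature and $E$ is compact, then $\dimH E>1$ implies that $E+\Gamma$ has positive area (see \cite{ST2}). No such condition guarantees interior points: Simon and Taylor \cite{ST} found a set of full measure whose sum with the unit circle $S^1$ has empty interior. Their main theorem is a positive result for the generalized products
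\[
P(A,B)=\{(x,z(x,y)):x\in A,\ y\in B\},
\]
where $z$ is $\mathcal C^2$ and $z_y\neq0$ away from the origin. For a pair of Cantor sets of measure zero it reads as follows.

\begin{theorem}[Simon, Taylor {\cite[Theorem 2.2(ii)]{ST}}]\label{thm:ST}
Let $A,B\subset\R$ be Cantor sets whose Newhouse thicknesses satisfy $\tau(A)\tau(B)>1$. If $\Gamma$ contains a $\mathcal C^2$ arc of non-vanishing curvature, then $P(A,B)+\Gamma$ has non-empty interior.
\end{theorem}

The thickness method was developed further by Jiang \cite{Ji} and by McDonald and Taylor \cite{MT}. Jung and Lai \cite{JL} obtained interior points for specially chosen pairs of Cantor sets, one of which may be very thin. Let $C_\gamma$ be the symmetric Cantor set with ratio $\gamma<\frac12$. Answering a question from \cite{ST}, Li, Shen and Wu \cite{LSW} recently proved that $(C_\gamma\times C_\gamma)+\Gamma$ has non-empty interior for every $\gamma>\frac14$ and every closed regular $\mathcal C^1$ curve $\Gamma$. This reaches the critical dimension $1$ for one family of sets. Their proof uses a range of slopes in which the projections of the four first-level squares cover an interval, and it needs $\Gamma$ to have a tangent with a suitable slope.

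In this paper we reach the critical dimension with no assumption on the position of the pieces of $E$, and for arbitrarily short arcs. Our method has two parts.
\begin{itemize}
\item We show that $E$ carries a measure whose typical projection has a continuous density. If the set where the density oscillates at scale $\delta$ has length at most $\delta^a$, then an average over directions improves $a$ by a fixed factor larger than one. After finitely many improvements this set is empty.
\item We show that a continuous density produces a covering property of the pieces of $E$. This property survives when lines are replaced by nearby $\mathcal C^1$ curves.
\end{itemize}

We first fix the notation used in the statements.

\begin{definition}\label{def:notation}
\begin{enumerate}
\item We write $X^\circ$ for the interior of $X$, and $|X|$ for the Lebesgue measure of $X\subset\R$. We put $\pi_\lambda(x,y)=x+\lambda y$. The image of a measure $\mu$ under a map $g$ is denoted by $g\mu$.
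\item A \emph{self-similar set} is the attractor of a finite family of contracting similarities, its \emph{generators}. No separation condition is assumed. A \emph{homothety} is a map $w\mapsto rw+b$ with $0<r<1$.
\item Two self-similar sets $A,B\subset\R$ are \emph{commensurable} if the logarithms of the contraction ratios of all their generators are rational multiples of one number.
\item An \emph{affine Cantor set} with $p\ge2$ branches is the attractor $A$ of maps $f_i(x)=r_ix+a_i$, $1\le i\le p$, where $0<|r_i|<1$ and the sets $f_i(A)$ are disjoint. Let $\Omega_{p,q}$ be the space of pairs $(A,B)$ of affine Cantor sets with $p$ and $q$ branches such that $\dimH A+\dimH B>1$. The coefficients of the generators identify $\Omega_{p,q}$ with an open subset of $\R^{2p+2q}$.
\end{enumerate}
\end{definition}

\subsection{Summary of main results}

\subsubsection{Main results when $\Gamma$ is not a line segment}
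\begin{enumerate}
\item In Theorem \ref{thm:main} we replace $\tau(A)\tau(B)>1$ by $\dimH A+\dimH B>1$ for self-similar sets which are equal or commensurable, and for an open dense subset of $\Omega_{p,q}$. The theorem also covers planar self-similar sets with no product structure.
\item Theorem \ref{thm:proj} gives H\"older continuous densities for typical projections of infinite convolutions.
\item Corollary \ref{cor:pinned} gives intervals in pinned distance sets, radial projections and product sets. Corollary \ref{cor:palis} gives intervals in $A\pm B$ for an open dense subset of $\Omega_{p,q}$.
\end{enumerate}

\subsubsection{Main result when $\Gamma$ is a polygon}
Theorem \ref{thm:polygon} applies to every planar self-similar set, and every product of two self-similar sets, of dimension greater than one. It shows that the sum with a polygon has non-empty interior unless all sides of the polygon point in a set of directions of dimension less than one.

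\section{The statements of our results}

\subsection{The case when $\Gamma$ is not a line segment}

\subsubsection{Generalized products and self-similar sets}

\begin{theorem}\label{thm:main}
Let $E\subset\R^2$ satisfy at least one of the following:
\begin{enumerate}
\item[(i)] $E=A\times B$, where $A,B\subset\R$ are self-similar, $\dimH A+\dimH B>1$, and either $A=B$ or $A$ and $B$ are commensurable.
\item[(ii)] $E$ is self-similar, $\dimH E>1$, and either all generators rotate by rational multiples of $\pi$ or some generator reverses orientation.
\item[(iii)] $E=A\times B$, where $(A,B)$ belongs to the open and dense set $\mathcal O_{p,q}\subset\Omega_{p,q}$ defined in Section \ref{sec:generic}.
\end{enumerate}
Let $\Phi$ be a $\mathcal C^1$ map from a neighborhood of $E$ to $\R^2$ whose derivative is invertible at some point of $E$. Let $\Gamma$ contain a regular $\mathcal C^1$ arc which is not a line segment. Then
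\[
\left(\Phi(E)+\Gamma\right)^\circ\neq\emptyset .
\]
\end{theorem}

The proof is given in Section \ref{sec:main}. The set $\mathcal O_{p,q}$ does not depend on $\Phi$ or $\Gamma$.

\begin{remark}
The choice $\Phi(x,y)=(x,z(x,y))$ gives $(P(A,B)+\Gamma)^\circ\ne\emptyset$ in cases (i) and (iii). The thickness may be arbitrarily small. For example, let $A=B$ consist of the numbers in $[0,1]$ having a base $b^2$ expansion with digits in $\{0,1,\dots,b-1,b^2-1\}$. Then $\dimH A>\frac12$, while $\tau(A)\le 1/(b^2-b-1)$.
\end{remark}

\begin{remark}
The assumptions on the dimension and on the arc are sharp. If $\dimH E<1$, then the sum of $E$ and a $\mathcal C^1$ arc has area zero. At dimension one, $(C_{1/4}\times C_{1/4})+S^1$ has area zero \cite{ST2}. The sum of $C_\gamma\times C_\gamma$ and a horizontal segment has area zero for every $\gamma<\frac12$.

Some structure is needed even for products. Let $A$ be a compact null set of dimension one. The unit circles with rational centers meet $A\times\R$ in a set whose projection to the second axis is null. Let $B$ be a compact set of positive length which avoids this projection. Then $(A\times B)+S^1$ contains no rational point. This is a variant of the example in \cite{ST}.
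\end{remark}

\begin{remark}
Two cases are not settled here: incommensurable pairs outside $\mathcal O_{p,q}$, and orientation-preserving planar systems with an irrational rotation. For these we prove only Theorem \ref{thm:polygon}.
\end{remark}

Theorem \ref{thm:main} rests on the following counterpart of \cite[Proposition 2.9]{ST}.

\begin{proposition}\label{prop:H}
Let $E$ be as in Theorem \ref{thm:main}. There is an open set $U\subset\R$ with $\dimH(\R\setminus U)<1$ which has the following property. Let $W$ be an open neighborhood of a point $w\in E$, let $I_0$ be an open interval containing $\alpha_0$, and let $H(\alpha,x,y)\in\mathcal C^1(I_0\times W)$. Assume that
\[
H_x(\alpha_0,w)\ne0\qquad\text{and}\qquad \frac{H_y(\alpha_0,w)}{H_x(\alpha_0,w)}\in U .
\]
Then there is an open interval $I\ni\alpha_0$ such that
\begin{equation}\label{eq:H}
\Big(\bigcap_{\alpha\in I}H(\alpha,E\cap W)\Big)^\circ\ne\emptyset .
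\end{equation}
For incommensurable pairs in case (iii) one can take $U=\R\setminus\{0\}$.
\end{proposition}

The proof appears in Section \ref{sec:H}.

\subsubsection{Projections with continuous density}

\begin{definition}\label{def:M}
Let $1<s\le2$ and $K\ge1$. The class $\cM(s,K)$ consists of the laws $\mu$ of almost surely convergent series $\sum_{i\ge0}Y_i$ of independent random vectors in $\R^2$ with the following property. For every $n\ge0$, the law $\mu_n$ of $2^n\sum_{i\ge n}Y_i$ is supported in $B(0,K)$ and satisfies
\[
\mu_n(B(z,r))\le Kr^s\qquad(z\in\R^2,\ r>0).
\]
\end{definition}

\begin{theorem}\label{thm:proj}
If $\mu\in\cM(s,K)$, then $\pi_\lambda\mu$ has a H\"older continuous density for all $\lambda\in\R$ outside a set of Hausdorff dimension less than one.
\end{theorem}

For background and the proof, see Section \ref{sec:proj}.

\subsubsection{Pinned distance sets, products and sums}

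For $\mathbf t\in\R^2$ and $\alpha>1$ let $\Delta^{(\alpha)}_{\mathbf t}(E)=\{\|w-\mathbf t\|_\alpha:w\in E\}$. Simon and Taylor \cite{ST} found intervals in these sets for products of thick Cantor sets. For a general compact planar set, Borges, Foster, Ou and Palsson \cite{BFOP} obtained an interval of Euclidean distances, for some pin, when $\dimH E>\frac74$. Orponen \cite{Or} and B\'ar\'any \cite{Ba} proved full dimension results for distance sets of self-similar sets. B\'ar\'any also showed that $\dimH(A\cdot A)=\min\{1,2\dimH A\}$ for self-similar $A\subset\R$.

\begin{corollary}\label{cor:pinned}
Let $E$ be as in Theorem \ref{thm:main}, let $\mathbf t\in\R^2$, and let $\alpha_0>1$.
\begin{enumerate}
\item[(a)] There is an open interval $I\ni\alpha_0$ such that $\big(\bigcap_{\alpha\in I}\Delta^{(\alpha)}_{\mathbf t}(E)\big)^\circ\ne\emptyset$.
\item[(b)] The radial projection of $E\setminus\{\mathbf t\}$ from $\mathbf t$ contains an arc.
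\item[(c)] The set $\{xy:(x,y)\in E\}$ contains an interval. In particular, $A\cdot A$ contains an interval for every self-similar set $A\subset\R$ with $\dimH A>\frac12$.
\end{enumerate}
\end{corollary}

Palis \cite{Pa} conjectured that the difference of two dynamically defined Cantor sets generically has measure zero or contains an interval. Moreira and Yoccoz \cite{MY} proved this using nonlinear perturbations. The version for affine Cantor sets is listed as open in \cite{GLW}. Takahashi \cite{Ta} proved a weaker form of it, in which a larger space of perturbations is allowed.

\begin{corollary}\label{cor:palis}
For all $p,q\ge2$ there is an open and dense subset of $\Omega_{p,q}$ on which both $A+B$ and $A-B$ contain intervals.
\end{corollary}

If $\dimH A+\dimH B<1$, then $A\pm B$ is null, and the pairs with $\dimH A+\dimH B=1$ are nowhere dense. So Corollary \ref{cor:palis} gives Palis' dichotomy on an open dense set of pairs of affine Cantor sets, in the sense of Definition \ref{def:notation}. It makes no claim about lower-dimensional subfamilies, such as the pairs $(C_\gamma,C_{\gamma'})$. Both corollaries are proved in Section \ref{sec:cor}.

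\subsection{The case when $\Gamma$ is a polygon}

In \cite{ST} there is a set of positive area whose sum with every rotated copy of the boundary of a fixed square has empty interior. Self-similar sets behave in the opposite way.

\begin{theorem}\label{thm:polygon}
Let $E\subset\R^2$ be a self-similar set with $\dimH E>1$, or let $E=A\times B$, where $A,B\subset\R$ are self-similar and $\dimH A+\dimH B>1$. There is a set $\Theta$ of directions with $\dimH\Theta<1$ such that:
\begin{enumerate}
\item[(a)] the projection of $E$ along any direction outside $\Theta$ contains an interval;
\item[(b)] $(E+\Gamma)^\circ\ne\emptyset$ whenever $\Gamma$ contains a segment with direction outside $\Theta$.
\end{enumerate}
In particular, in the product case $A+\lambda B$ contains an interval for almost every $\lambda$.
\end{theorem}

The proof is given in Section \ref{sec:polygon}.

\section{History and proof for Theorem \ref{thm:proj}}\label{sec:proj}

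\subsection{History}

If a planar measure has finite $s$-energy and $1<s<2$, then almost all of its projections lie in the Sobolev space $H^{(s-1)/2}$. This line of results goes back to Marstrand, Kaufman and Falconer; see \cite{Mat,PSc}. Continuity would require more than half a derivative, so it never follows in this way.

For self-similar measures, Shmerkin and Solomyak \cite{SS} proved absolute continuity outside a zero-dimensional set of directions. Shmerkin's $L^q$ theory \cite{Sh} gives Frostman exponents arbitrarily close to one for many such projections. Absolute continuity in prescribed directions was obtained recently under nonlinearity or Diophantine assumptions \cite{ARW,JS}. These results do not give a continuous density. The exceptional set in Theorem \ref{thm:proj} can contain a dense $G_\delta$ set, by an example of Nazarov, Peres and Shmerkin \cite{NPS}.

Our proof uses only the classical $L^2$ estimates, which we recall in Lemmas \ref{lem:base} and \ref{lem:pairs}. The new step is Lemma \ref{lem:step}. Its reduction to well separated pairs is in the spirit of the broad--narrow arguments of harmonic analysis \cite{BG}.

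\subsection{Preliminaries for the proof of Theorem \ref{thm:proj}}

Fix $s$ and $K$, and write $\cM=\cM(s,K)$. Interchanging the coordinates if necessary, we may restrict to $\lambda\in[-1,1]$. The constants implied by $\lesssim$, and the meaning of ``large $N$'', do not depend on $\mu\in\cM$ or on $\lambda$.

For each $\mu\in\cM$ fix a series as in Definition \ref{def:M}, and let $\sigma_n$ be the law of $\sum_{i<n}Y_i$. Then $\mu_n\in\cM$, and $\mu$ is the law of $u+2^{-n}w$, where $u$ and $w$ are independent with laws $\sigma_n$ and $\mu_n$. Hence $\sigma_n$ is supported in $B(0,2K)$, and
\begin{equation}\label{eq:sigma}
\sigma_n(B(z,r))\le\mu(B(z,r+K2^{-n}))\lesssim r^s\qquad(r\ge2^{-n}).
\end{equation}

Choose a smooth $\phi\ge0$ of integral one which is supported in $[-2,2]$ and positive on $[-1,1]$. Put $\phi_N(t)=2^N\phi(2^Nt)$ and $\psi_N=\phi_N-\phi_{N-1}$. Define
\begin{align*}
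D_N\mu(\lambda,t)&=\int\psi_N(t-\pi_\lambda w)\,d\mu(w),\\
M_N(\mu,\lambda)&=2^N\sup_t\mu\{w:|t-\pi_\lambda w|\le2^{-N}\}.
\end{align*}
Norms of $D_N\mu$ are taken in the variable $t$. Directly from the definitions,
\begin{equation}\label{eq:trivial}
\|D_N\mu\|_\infty\lesssim M_N(\mu,\lambda)\lesssim\|\phi_N*\pi_\lambda\mu\|_\infty,\qquad
|\partial_tD_N\mu|+|\partial_\lambda D_N\mu|\lesssim4^N,
\end{equation}
and
\begin{equation}\label{eq:renorm}
D_{k+m}\mu(\lambda,t)=2^k\int D_m\mu_k\big(\lambda,2^k(t-\pi_\lambda u)\big)\,d\sigma_k(u).
\end{equation}

\begin{definition}
A property of $(\mu,N,\lambda)$ holds \emph{typically} if there are $C,c>0$ such that, for every $\mu\in\cM$ and $N\ge1$, the set of $\lambda\in[-1,1]$ where it fails has measure at most $C2^{-cN}$. Let
\[
\kappa=\inf\{\kappa'>0:\ M_N(\mu,\lambda)\le2^{\kappa'N}\text{ typically}\}\in[0,1],
\]
and let
\[
Z_N(\mu,\lambda,\varepsilon)=\{t:|D_N\mu(\lambda,t)|>2^{(\kappa-\varepsilon)N}\}.
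\]
A number $a>0$ is \emph{admissible} if there is $\varepsilon>0$ such that $|Z_N(\mu,\lambda,\varepsilon)|\le2^{-aN}$ typically.
\end{definition}

Only large $N$ matter in this definition. Also $\varepsilon$ may always be decreased, since this shrinks $Z_N$. We will show that every $a>0$ is admissible.

\begin{lemma}\label{lem:base}
The number $(s-1)/4$ is admissible.
\end{lemma}

\begin{proof}
Put $b=(s-1)/2$. Since $\psi_0$ has integral zero, $|\widehat{\psi_N}(r)|^2\lesssim(2^{-N}|r|)^b$. We apply Plancherel's theorem, the substitution $\xi=(r,\lambda r)$, and the Fourier formula for the energy \cite[Theorem 3.10]{Mat}:
\begin{align*}
\int_{-1}^1\|D_N\mu\|_2^2\,d\lambda&\lesssim2^{-bN}\int_{\R^2}|\widehat\mu(\xi)|^2|\xi|^{b-1}\,d\xi\\
&\lesssim2^{-bN}\iint\frac{d\mu(u)\,d\mu(v)}{|u-v|^{1+b}}\lesssim2^{-bN}.
\end{align*}
The last step uses $1+b<s$. As $\kappa\ge0$, Chebyshev's inequality gives $\int|Z_N(\mu,\lambda,b/8)|\,d\lambda\lesssim2^{-3bN/4}$. By Markov's inequality, $b/2$ is admissible.
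\end{proof}

The next lemma controls the differences of $\pi_\lambda\sigma_k$ down to the scale $2^{-sk}$. This is finer than the natural scale $2^{-k}$, which is the source of the gain in Lemma \ref{lem:step}.

\begin{lemma}\label{lem:pairs}
If $\delta\ge2^{-sk}$, then
\[
\int_{-1}^1\sup_{z\in\R}\,(\sigma_k\times\sigma_k)\{(u,v):|\pi_\lambda(u-v)-z|\le\delta\}\,d\lambda\lesssim\delta .
\]
\end{lemma}

\begin{proof}
Let $p_i=\pi_\lambda\sigma_k([i\delta,(i+1)\delta))$. For each $z$, the measure in question is bounded by at most four sums of the form $\sum_ip_ip_{i+l}$. By the Cauchy--Schwarz inequality, it is at most
\[
4\sum_ip_i^2\le4(\sigma_k\times\sigma_k)\{(u,v):|\pi_\lambda(u-v)|\le\delta\}.
\]
For $w\ne0$ we have $|\{\lambda\in[-1,1]:|\pi_\lambda w|\le\delta\}|\lesssim\delta/|w|$. Hence, by \eqref{eq:sigma} and $s>1$, the integral is
\[
\lesssim(\sigma_k\times\sigma_k)\{|u-v|\le2^{-k}\}+\iint_{|u-v|>2^{-k}}\frac{\delta}{|u-v|}\,d\sigma_k\,d\sigma_k\lesssim2^{-sk}+\delta. \qedhere
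\]
\end{proof}

\subsection{Improving the exponent}

\begin{lemma}\label{lem:step}
If $a$ is admissible, then so is every $a'$ with $0<a'<\frac{2s}{s+1}\,a$.
\end{lemma}

\begin{proof}
Let $\varepsilon$ correspond to $a$. Choose $\eta>0$ so small that
\begin{equation}\label{eq:eta}
\eta\le\frac\varepsilon6,\qquad\frac{4\eta}{s-1}<\frac16,\qquad a'+11\eta+\frac{4\eta}{s-1}\le\frac{2s}{s+1}\,a .
\end{equation}
Fix $\mu\in\cM$ and a large $N$, and set
\[
m=\Big\lfloor\frac{sN}{s+1}\Big\rfloor,\qquad k=N-m,\qquad j=\Big\lceil\frac{4\eta N}{s-1}\Big\rceil .
\]
Then $N/2\le m\le sk$ and $k-j\ge N/6$. We abbreviate
\[
\sigma=\sigma_k,\qquad\widetilde D=D_m\mu_k,\qquad Z(\lambda)=Z_N(\mu,\lambda,\eta),\qquad\vartheta=2^{\kappa m-3\eta N}.
\]
Let $G$ be the set of $\lambda\in[-1,1]$ for which
\begin{gather}
M_k(\mu,\lambda),\ M_{k-j}(\mu_j,\lambda)\le2^{\kappa k+\eta N},\qquad M_m(\mu_k,\lambda)\le2^{\kappa m+\eta N},\label{eq:Ga}\\
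|\{t:|\widetilde D(\lambda,t)|>\vartheta\}|\le2^{-am},\label{eq:Gb}\\
\sup_z\,(\sigma\times\sigma)\{(u,v):|\pi_\lambda(u-v)-z|\le2^{-m}\}\le2^{-m+\eta N}.\label{eq:Gc}
\end{gather}
Typically $\lambda\in G$. For \eqref{eq:Ga} this follows from the definition of $\kappa$, because $k$, $k-j$ and $m$ are at least $N/6$. For \eqref{eq:Gb} it follows from the admissibility of $a$, because $\vartheta\ge2^{(\kappa-\varepsilon)m}$. For \eqref{eq:Gc} it follows from Lemma \ref{lem:pairs} and Markov's inequality.

\medskip
\noindent\textbf{Step 1: a point of $Z(\lambda)$ gives many separated pairs.}
Let $\lambda\in G$ and $t\in Z(\lambda)$. Put $R=2K+4$. The integrand in \eqref{eq:renorm} vanishes outside the strip
\[
T=\{u:|t-\pi_\lambda u|\le R2^{-k}\}.
\]
By \eqref{eq:Ga} and \eqref{eq:trivial},
\[
\sigma(T)\lesssim2^{-k}M_k(\mu,\lambda)\le2^{(\kappa-1)k+\eta N},\qquad\|\widetilde D(\lambda,\cdot)\|_\infty\lesssim2^{\kappa m+\eta N}.
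\]
Consider the set
\[
S=\{u:|\widetilde D(\lambda,2^k(t-\pi_\lambda u))|>2\vartheta\}\subset T .
\]
The left side of \eqref{eq:renorm} exceeds $2^{\kappa N-\eta N}$ in absolute value. The contribution of $T\setminus S$ to the right side is $\lesssim2^k\vartheta\,\sigma(T)\lesssim2^{\kappa N-2\eta N}$. Therefore
\begin{equation}\label{eq:S}
\sigma(S)\gtrsim2^{(\kappa-1)k-2\eta N}.
\end{equation}

Next we show that $S$ is not concentrated in a ball $B(z,2^{-j})$. Let
\[
u=\sum_{i<k}Y_i,\qquad u'=\sum_{i<j}Y_i,\qquad w'=2^j\sum_{i\ge j}Y_i .
\]
If $u\in T\cap B(z,2^{-j})$, then
\[
|u'-z|\le(1+2K)2^{-j}\quad\text{and}\quad|\pi_\lambda w'-2^j(t-\pi_\lambda u')|\le(R+2K)2^{j-k}.
\]
The vectors $u'$ and $w'$ are independent, with laws $\sigma_j$ and $\mu_j$. By \eqref{eq:sigma}, \eqref{eq:Ga} and $(s-1)j\ge4\eta N$,
\[
\sigma(T\cap B(z,2^{-j}))\lesssim2^{-sj}\,2^{j-k}M_{k-j}(\mu_j,\lambda)\le2^{(\kappa-1)k-3\eta N}.
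\]
By \eqref{eq:S}, the left side is at most $\sigma(S)/2$ for large $N$. So at least half of the mass of $S\times S$ lies on pairs with $|u-v|>2^{-j}$. For $u=(u_1,u_2)$ and $v=(v_1,v_2)$ in $T$ we have $|u-v|\le2|u_2-v_2|+2R2^{-k}$. Hence, for large $N$, these pairs belong to
\[
\mathcal P=\{(u,v):|u_2-v_2|\ge2^{-j-2}\}.
\]
Using \eqref{eq:S} and $\kappa\ge0$, we conclude that
\begin{equation}\label{eq:manypairs}
(\sigma\times\sigma)\big((S\times S)\cap\mathcal P\big)\gtrsim2^{-2k-4\eta N}.
\end{equation}

\medskip
\noindent\textbf{Step 2: freezing the direction in $\widetilde D$.}
Divide $[-1,1]$ into $O(2^{m+5\eta N})$ intervals of length at most $2^{-m-5\eta N}$. Let $I$ be one of them which meets $G$, and fix $\lambda_I\in I\cap G$. For $\lambda\in I$ and $|w|\le K$, the difference
\[
\psi_m(t-\pi_\lambda w)-\psi_m(t-\pi_{\lambda_I}w)
\]
is $O(4^m|I|)$, and it vanishes unless $|t-\pi_{\lambda_I}w|\le(4+K)2^{-m}$. Thus
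\[
\|\widetilde D(\lambda,\cdot)-\widetilde D(\lambda_I,\cdot)\|_\infty\lesssim2^m|I|\,M_m(\mu_k,\lambda_I)\le2^{\kappa m-4\eta N}.
\]
For large $N$ the left side is therefore at most $\vartheta$. Define
\[
X=\{t:|\widetilde D(\lambda_I,2^kt)|>\vartheta\},\qquad h(z)=\int\mathbf 1_X(t)\mathbf 1_X(t+z)\,dt .
\]
By \eqref{eq:Gb},
\begin{equation}\label{eq:h}
\int h=|X|^2\le2^{-2k-2am}.
\end{equation}
If $\lambda\in I\cap G$ and $t\in Z(\lambda)$, then every $u$ in the corresponding set $S$ satisfies $t-\pi_\lambda u\in X$. So \eqref{eq:manypairs} gives
\[
\mathbf 1_{Z(\lambda)}(t)\lesssim2^{2k+4\eta N}\iint_{\mathcal P}\mathbf 1_X(t-\pi_\lambda u)\mathbf 1_X(t-\pi_\lambda v)\,d\sigma(u)\,d\sigma(v).
\]
Integrating in $t$, we obtain for $\lambda\in I\cap G$ that
\begin{equation}\label{eq:Zbound}
|Z(\lambda)|\lesssim2^{2k+4\eta N}\iint_{\mathcal P}h(\pi_\lambda(u-v))\,d\sigma(u)\,d\sigma(v).
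\end{equation}

\medskip
\noindent\textbf{Step 3: averaging over the direction.}
The function $h$ is the same for all $\lambda\in I$. For $(u,v)\in\mathcal P$ in the support of $\sigma\times\sigma$, the map $\lambda\mapsto\pi_\lambda(u-v)$ is affine, with slope between $2^{-j-2}$ and $4K$ in absolute value. Since $4K|I|\le2^{-m}$ for large $N$,
\[
\int_Ih(\pi_\lambda(u-v))\,d\lambda\le2^{j+2}\int h(z)\,\mathbf 1\{|\pi_{\lambda_I}(u-v)-z|\le2^{-m}\}\,dz .
\]
We integrate this over $(u,v)$, and use \eqref{eq:Gc} at $\lambda_I$ together with \eqref{eq:h} and \eqref{eq:Zbound}. The result is
\[
\int_{I\cap G}|Z(\lambda)|\,d\lambda\lesssim2^{2k+4\eta N}\cdot2^j\cdot2^{-m+\eta N}\cdot2^{-2k-2am}.
\]
Summing over the intervals $I$ and using \eqref{eq:eta}, we get
\[
\int_G|Z(\lambda)|\,d\lambda\lesssim2^{j+10\eta N-2am}\lesssim2^{-(a'+\eta)N}.
\]
By Markov's inequality, $|Z(\lambda)|\le2^{-a'N}$ typically.
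\end{proof}

\subsection{Proof of Theorem \ref{thm:proj}}

We first prove an estimate which is uniform over $\cM$. It will be used again in Section \ref{sec:generic}.

\begin{lemma}\label{lem:uniform}
There are $C>0$ and $0<c<1$, depending only on $s$ and $K$, such that for all $\mu\in\cM$ and $N\ge1$,
\[
|\{\lambda\in[-1,1]:\|D_N\mu(\lambda,\cdot)\|_\infty>2^{-cN}\}|\le C2^{-cN}.
\]
\end{lemma}

\begin{proof}
Since $2s/(s+1)>1$, Lemma \ref{lem:base} and finitely many applications of Lemma \ref{lem:step} show that $a=4$ is admissible. Let $\varepsilon\in(0,1)$ correspond to it. If $|D_N\mu(\lambda,t)|>2\cdot2^{(\kappa-\varepsilon)N}$ for some $t$, then by \eqref{eq:trivial} the set $Z_N(\mu,\lambda,\varepsilon)$ contains an interval of length $\gtrsim2^{-3N}$. For large $N$ this length exceeds $2^{-4N}$. Hence, typically,
\begin{equation}\label{eq:gain}
\|D_N\mu\|_\infty\le2\cdot2^{(\kappa-\varepsilon)N}.
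\end{equation}
Suppose that $\kappa>0$. We may assume that $\varepsilon<\kappa$. Put $n_0=\lceil(\kappa-\varepsilon)N\rceil$, and apply \eqref{eq:gain} at every scale $n\in(n_0,N]$. The measures of the exceptional sets are bounded by a geometric series. So, typically,
\[
M_N(\mu,\lambda)\lesssim\|\phi_{n_0}\|_\infty+\sum_{n_0<n\le N}\|D_n\mu\|_\infty\lesssim2^{(\kappa-\varepsilon)N}.
\]
This contradicts the definition of $\kappa$. Thus $\kappa=0$, and \eqref{eq:gain} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Let $\Theta_N$ be the set of $\lambda\in[-1,1]$ with $\|D_N\mu\|_\infty>2\cdot2^{-cN}$. For large $N$, \eqref{eq:trivial} shows that $\|D_N\mu\|_\infty>2^{-cN}$ on every dyadic subinterval of $[-1,1]$ of length $2^{-3N}$ which meets $\Theta_N$. By Lemma \ref{lem:uniform} there are $O(2^{(3-c)N})$ such intervals. Hence $\dimH(\limsup_N\Theta_N)\le1-c/3$.

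For every other $\lambda$, the series $\phi_0*\pi_\lambda\mu+\sum_{N\ge1}D_N\mu(\lambda,\cdot)$ converges uniformly, and its sum is the density of $\pi_\lambda\mu$. For large $N$, the values of the $N$th term at $t$ and $t'$ differ by $O(\min\{2^{-cN},4^N|t-t'|\})$. So the sum is H\"older continuous.
\end{proof}

\section{Proof of Proposition \ref{prop:H}}\label{sec:H}

\subsection{Homogeneous subsystems}\label{sec:sub}

The following reduction is standard; compare \cite{PSh,Or}. We include the proof because we need some additional properties.

\begin{lemma}\label{lem:sub}
Let $F$ be a self-similar set in $\R$ or $\R^2$, and let $0<s<\dimH F$. There are compositions $g_1,\dots,g_M$ of the generators such that:
\begin{enumerate}
\item the sets $g_i(F)$ are pairwise disjoint;
\item the $g_i$ have a common linear part $T$, whose ratio $\rho$ satisfies $M\rho^s>1$;
\item the number of occurrences of each generator in $g_i$ does not depend on $i$.
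\end{enumerate}
If $F\subset\R$, or if $F$ is as in Theorem \ref{thm:main}(ii), the $g_i$ can be taken to be homotheties.
\end{lemma}

\begin{proof}
Fix $s<s'<\dimH F$. For small $\delta$, the set $F$ contains at least $\delta^{-s'}$ points at mutual distances greater than $2\delta\operatorname{diam}F$. Each of them lies in a set $g(F)$, where $g$ is a composition of $O(\log(1/\delta))$ generators whose ratio is at most $\delta$ and comparable to $\delta$. These sets are disjoint.

In complex notation, the linear part of $g$ is $z\mapsto\zeta z$ or $z\mapsto\zeta\bar z$. Here $\zeta$ is a monomial of degree $O(\log(1/\delta))$ in the multipliers of the generators and their conjugates. So the linear part and the numbers of occurrences take at most $(\log(1/\delta))^{O(1)}$ values. We keep the maps with the most frequent value. For small $\delta$ they satisfy (1)--(3).

Properties (1)--(3) are preserved if we pass to all $n$-fold compositions. For suitable $n$ this gives homotheties if $F\subset\R$, if all rotations are rational, or if $T$ reverses orientation. In the remaining case of (ii), we first compose each $g_i$ on the right with a fixed orientation-reversing generator. This changes $\rho$ by a constant factor, which is harmless for small $\delta$.
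\end{proof}

Let $\mu$ be the self-similar measure with equal weights for $g_1,\dots,g_M$. By (1) and (2), $\mu(B(z,r))\lesssim r^s$. Moreover, $\mu$ is the law of $\sum_{i\ge0}T^iX_i$, where the $X_i$ are independent and uniformly distributed on $\{g_1(0),\dots,g_M(0)\}$. Regroup the series by setting
\begin{equation}\label{eq:regroup}
Y_n=\sum_{i:\ 2^{-n-1}<\rho^i\le2^{-n}}T^iX_i .
\end{equation}
Then each $\mu_n$ is the image of $\mu$ under a linear similarity with ratio in $(\rho,1]$. Thus $\mu\in\cM(s,K)$ for some $K$ if $F\subset\R^2$ and $s>1$.

For a product $A\times B$ with $\dimH A+\dimH B>1$, we apply the lemma to each factor, with exponents satisfying $s_1+s_2>1$. The same regrouping in each coordinate shows that the product measure belongs to $\cM(s_1+s_2,K)$ for some $K$. If $A=B$, we use the same maps in both factors. If $A$ and $B$ are commensurable, we pass to iterates to make the two ratios equal. We have proved the following.

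\begin{lemma}\label{lem:measure}
Every set $E$ in Theorem \ref{thm:polygon} carries a measure $\mu\in\cM(s,K)$ for some $s>1$ and $K$. In cases (i) and (ii) of Theorem \ref{thm:main}, we can take $\mu$ to be the self-similar measure with equal weights for homotheties $g_1,\dots,g_M$ which have a common ratio $\rho$ and map $E$ into itself.
\end{lemma}

In the latter cases we write $E'\subset E$ for the support of $\mu$. For a word $u=u_1\dots u_n$ we put $g_u=g_{u_1}\circ\dots\circ g_{u_n}$.

\subsection{Recurrent sets}

We use a simple version of the recurrent compact set criterion of Moreira and Yoccoz \cite{MY}. A \emph{diagonal map} is a map $g(x,y)=(rx,r'y)+b$ with $0<r,r'<1$. It satisfies
\begin{equation}\label{eq:pull}
\pi_\lambda\circ g-t=r(\pi_{\lambda'}-t'),\qquad\text{where}\quad\lambda'=\lambda\frac{r'}{r},\quad t'=\frac{t-\pi_\lambda b}{r}.
\end{equation}

\begin{definition}\label{def:rec}
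Let $\Lambda\subset\R\setminus\{0\}$ be a non-degenerate compact interval, and let $J\subset\R$ be non-empty and compact. We call $\Lambda\times J$ \emph{recurrent} for a compact set $E$ if there are $\beta>0$ and a finite family $\cG$ of diagonal maps sending $E$ into itself, such that for every $(\lambda,t)\in\Lambda\times J$ some $g\in\cG$ satisfies
\[
\lambda'\in\Lambda\qquad\text{and}\qquad[t'-\beta,t'+\beta]\subset J .
\]
The interior points of such intervals $\Lambda$ are the \emph{stable slopes} of $E$.
\end{definition}

The set of stable slopes is open. Note also that $J^\circ\ne\emptyset$.

Given a recurrent set, fix a closed square $Q\supset E$ centered at the origin, so large that $g(Q)\subset Q$ for all $g\in\cG$. We call $F\in\mathcal C^1(Q)$ \emph{$(\lambda,\delta)$-flat} if $F_x$ does not vanish and
\[
\Big|\frac{F_x(v)}{F_x(v')}-1\Big|\le\delta,\qquad\Big|\frac{F_y(v)}{\lambda F_x(v')}-1\Big|\le\delta\qquad(v,v'\in Q).
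\]
For such $F$ we put $t(F)=-F(0)/F_x(0)$.

\begin{lemma}\label{lem:flat}
If $\Lambda\times J$ is recurrent for $E$, there is $\delta>0$ such that every $(\lambda,\delta)$-flat function $F$ with $(\lambda,t(F))\in\Lambda\times J$ has a zero in $E$. In particular, $J\subset\pi_\lambda E$ for all $\lambda\in\Lambda$.
\end{lemma}

\begin{proof}
Choose $g\in\cG$ for the point $(\lambda,t)$, where $t=t(F)$. By the chain rule, $F\circ g$ is $(\lambda',\delta)$-flat. We may normalize $F_x(0)=1$. Then $F_x=1+O(\delta)$ and $F_y=\lambda+O(\delta)$ on $Q$, so $F(b)=-t+\pi_\lambda b+O(\delta)$. Hence
\[
t(F\circ g)=-\frac{F(b)}{rF_x(b)}=t'+O(\delta),
\]
with a constant depending only on $\Lambda$, $J$ and $\cG$. If $\delta$ is small, then $t(F\circ g)\in J$, and $F\circ g$ again satisfies the hypotheses.

By induction there are maps $h_1,h_2,\ldots\in\cG$ such that $G_n=h_1\circ\dots\circ h_n$ satisfies $t(F\circ G_n)\in J$ for all $n$. Since $J$ is bounded and $(F\circ G_n)_x(0)\to0$, we get $F(G_n(0))\to0$. The nested rectangles $G_n(Q)$ all meet $E$, so they shrink to a point of $E$. The function $F$ vanishes at this point. The last assertion is the case $F=\pi_\lambda-t$.
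\end{proof}

\begin{lemma}\label{lem:zoom}
Let $\lambda_0$ be a stable slope of $E$. Let $H\in\mathcal C^1(I_0\times W)$ satisfy $H_x\ne0$ and $H_y/H_x=\lambda_*$ at $(\alpha_0,w)$. Suppose that there are diagonal maps $h_n(x,y)=(r_nx,r_n'y)+b_n$ with
\[
h_n(E)\subset E,\qquad b_n\to w,\qquad r_n,r_n'\to0,\qquad\lambda_*r_n'/r_n\to\lambda_0 .
\]
Then \eqref{eq:H} holds for some open interval $I\ni\alpha_0$.
\end{lemma}

\begin{proof}
Take a recurrent set $\Lambda\times J$ with $\lambda_0\in\Lambda$, and take $\delta$ from Lemma \ref{lem:flat}. Fix a large $n$ and put $F_{\alpha,c}(v)=H(\alpha,h_n(v))-c$. Since $H$ is $\mathcal C^1$, this function is $(\lambda_0,\delta)$-flat on $Q$ for all $\alpha$ near $\alpha_0$. Choose $c_0$ with $t(F_{\alpha_0,c_0})\in J^\circ$. Then $t(F_{\alpha,c})\in J$ for all $(\alpha,c)$ near $(\alpha_0,c_0)$. For these parameters Lemma \ref{lem:flat} gives $c\in H(\alpha,E\cap W)$.
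\end{proof}

\subsection{Proof of Proposition \ref{prop:H} in cases (i) and (ii)}

Let $\mu$, $E'$ and $g_1,\dots,g_M$ be as in Lemma \ref{lem:measure}.

\begin{lemma}\label{lem:stable}
If $\lambda\ne0$ and $\pi_\lambda\mu$ has a continuous density $f$, then $\lambda$ is a stable slope of $E$.
\end{lemma}

\begin{proof}
Let $\ell=\operatorname{diam}\pi_\lambda E'$ and $J=\{t:f(t)\ge1/(4\ell)\}$. This set is compact, and it is non-empty because $\int f=1$. By uniform continuity we can fix $n$ such that
\begin{equation}\label{eq:local}
\pi_\lambda\mu([t-\ell\rho^n,t+\ell\rho^n])\le3\ell\rho^nf(t)\qquad(t\in J).
\end{equation}
Let $t\in J$. For a word $u$ of length $n$, put $t_u=\rho^{-n}(t-\pi_\lambda g_u(0))$. Self-similarity and the continuity of $f$ give
\[
f(t)=(M\rho)^{-n}\sum_uf(t_u).
\]
If $f(t_u)>0$, then $t\in\pi_\lambda g_u(E')$, so $\pi_\lambda g_u(E')$ lies in the interval in \eqref{eq:local}. Each such word contributes $M^{-n}$ to the measure of that interval. Hence there are at most $3\ell(M\rho)^nf(t)$ such words, and one of them satisfies $f(t_u)\ge1/(3\ell)$.

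For some $\beta>0$, the closed $2\beta$-neighborhood of $\{f\ge1/(3\ell)\}$ is contained in $J$. If $\lambda$ moves in a sufficiently short interval $\Lambda$ centered at its original value, then each $t_u$ moves by less than $\beta$. Homotheties do not change the slope in \eqref{eq:pull}. So $\Lambda\times J$ is recurrent.
\end{proof}

Let $U$ be the set of stable slopes of $E$. It is open, and $\dimH(\R\setminus U)<1$ by Theorem \ref{thm:proj} and Lemma \ref{lem:stable}. By Lemma \ref{lem:zoom}, it remains to find homotheties which map $E$ into $E\cap V$ for an arbitrary neighborhood $V$ of $w$.

In case (ii), choose a composition $g$ of generators with $g(E)\subset V$. If all rotations are rational, a power of $g$ is a homothety. Otherwise let $h$ be an orientation-reversing generator; then one of $g^2$ and $(g\circ h)^2$ is a homothety.

In case (i), choose compositions $f$ and $f'$ of the generators of $A$ and $B$ with $f(A)\times f'(B)\subset V$. In the commensurable case, $f^{2a}\times(f')^{2b}$ is a homothety for suitable positive integers $a,b$. If $A=B$, we use $(f\circ f')^2\times(f'\circ f)^2$. This proves the proposition in cases (i) and (ii). \qed

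\subsection{Proof of Proposition \ref{prop:H} in case (iii)}\label{sec:generic}

When a commensurable pair is perturbed, the maps $g_i$ are no longer homotheties, and the slope drifts. We correct the drift by using two families of maps, one which increases the slope and one which decreases it. The next lemma lets us prescribe the last map in a composition.

\begin{lemma}\label{lem:equi}
Let $\mu$ and $g_1,\dots,g_M$ be as in the second part of Lemma \ref{lem:measure}, and let $h$ be a homothety. Put
\[
\nu_n=M^{-n}\sum_{|u|=n}(g_u\circ h)\mu .
\]
For almost every $\lambda\in[-1,1]$, the measures $\pi_\lambda\nu_n$ have continuous densities for large $n$, and these converge uniformly to the continuous density of $\pi_\lambda\mu$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $h$. Write $h(w)=rw+b$. In the notation of Section \ref{sec:sub}, $\nu_n$ is the law of
\begin{equation}\label{eq:nu}
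\sum_{i<n}\rho^iX_i+\rho^n(rX_n+b)+\sum_{i>n}\rho^irX_i .
\end{equation}
This differs from $\sum_i\rho^iX_i$ by $O(\rho^n)$. Hence $\nu_n(B(z,\delta))\lesssim\delta^s$ for $\delta\ge\rho^n$. If $\delta<\rho^n$, the terms of $\nu_n$ which charge $B(z,\delta)$ have total weight $\lesssim\rho^{ns}$, and each measure $(g_u\circ h)\mu$ gives this ball mass $\lesssim(\delta/\rho^n)^s$. So the bound holds for all $\delta$, uniformly in $n$. The tail of \eqref{eq:nu} starting at the index $i$, multiplied by $\rho^{-i}$, has law $\nu_{n-i}$ if $i\le n$. If $i>n$, its law is the dilate of $\mu$ by $r$. Regrouping as in \eqref{eq:regroup}, we see that all the $\nu_n$ belong to one class $\cM(s,K')$.

Let $N_n=\lfloor\frac n4\log_2(1/\rho)\rfloor$. By Lemma \ref{lem:uniform}, outside a set of $\lambda$ of measure $O(2^{-cN_n})$ we have $\|D_N\nu_n\|_\infty\le2^{-cN}$ for all $N>N_n$. We apply the Borel--Cantelli lemma. For almost every $\lambda$ and all large $n$, the measure $\pi_\lambda\nu_n$ has a continuous density which is uniformly within $O(2^{-cN_n})$ of $\phi_{N_n}*\pi_\lambda\nu_n$. Moreover,
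\[
\|\phi_{N_n}*(\pi_\lambda\nu_n-\pi_\lambda\mu)\|_\infty\lesssim4^{N_n}\rho^n\le\rho^{n/2}.
\]
Finally, by Theorem \ref{thm:proj}, $\phi_{N_n}*\pi_\lambda\mu$ converges uniformly to the density of $\pi_\lambda\mu$ for almost every $\lambda$.
\end{proof}

For $\omega=(A,B)\in\Omega_{p,q}$, denote the generators of $A$ and $B$ by $f_i$ and $f_j'$, and their multipliers by $r_i$ and $r_j'$.

\begin{lemma}\label{lem:generic}
Let $\mathcal V\subset\Omega_{p,q}$ be non-empty and open, and prescribe a sign. There are a non-empty open set $\mathcal V'\subset\mathcal V$ and a set $\Lambda\times J$, with $\Lambda$ of the prescribed sign, which is recurrent for $A\times B$ for every $(A,B)\in\mathcal V'$.
\end{lemma}

\begin{proof}
Choose $\omega_0\in\mathcal V$ for which all the numbers $\log|r_i|$ and $\log|r_j'|$ are rational. This pair is commensurable. Let $\mu$, $E'$ and $g_1,\dots,g_M$ be the objects constructed for it in Section \ref{sec:sub}. For $i=1,2$, choose positive even integers $m_i,m_i'$ such that
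\[
k_i=f_i^{m_i}\times(f_i')^{m_i'}
\]
is a homothety at $\omega_0$.

Choose $\lambda\in(-1,1)$ of the prescribed sign for which the conclusion of Lemma \ref{lem:equi} holds for each of the countably many homotheties $k_i\circ g_v$. Let $J$ be a non-degenerate compact interval on which the density of $\pi_\lambda\mu$ is positive. Since $J\subset\pi_\lambda E'$, we can fix a word $v$ and $\beta>0$ such that $J$ contains the closed $2\beta$-neighborhood of $\pi_\lambda g_v(E')$. Put
\[
\cG_i=\{g_u\circ k_i:|u|=n\}\qquad(i=1,2).
\]
For large $n$, Lemma \ref{lem:equi} with $h=k_i\circ g_v$ shows that $J\subset\bigcup_{g\in\cG_i}\pi_\lambda g(g_v(E'))$. In the notation of \eqref{eq:pull}, this says that for each $t\in J$ and each $i$,
\begin{equation}\label{eq:return}
t'\in\pi_\lambda g_v(E')\quad\text{for some }g\in\cG_i .
\end{equation}

Now let $\omega$ vary near $\omega_0$, keeping fixed the words in the generators which define our maps. The maps remain diagonal, and they send the perturbed set $A\times B$ into itself. For each of them, $\log(r'/r)$ is a linear form in the coordinates $\log|r_i|,\log|r_j'|$ which vanishes at $\omega_0$. By Lemma \ref{lem:sub}(3), the maps $g_1,\dots,g_M$ all have the same form $\chi$. The form of $k_i$ is $\chi_i=m_i'\log|r_i'|-m_i\log|r_i|$. So every map in $\cG_i$ multiplies slopes by $e^{L_i}$, where $L_i=n\chi+\chi_i$. We have
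\[
L_1\wedge L_2=\chi_1\wedge\chi_2+n\,\chi\wedge(\chi_2-\chi_1)\qquad\text{and}\qquad\chi_1\wedge\chi_2\ne0 .
\]
Hence we can fix a large $n$ for which \eqref{eq:return} holds and $L_1,L_2$ are linearly independent.

Let $\Lambda=\{\lambda e^\xi:|\xi|\le\theta\}$. Choose $\theta>0$ and an open neighborhood $\mathcal V_0\subset\mathcal V$ of $\omega_0$ so small that replacing $(\lambda,\omega_0)$ by any point of $\Lambda\times\mathcal V_0$ changes $t'$ by less than $\beta$, for all $t\in J$ and $g\in\cG_1\cup\cG_2$. By the independence of $L_1$ and $L_2$, the open set
\[
\mathcal V'=\{\omega\in\mathcal V_0:-\theta<L_1(\omega)<0<L_2(\omega)<\theta\}
\]
is non-empty. Let $\omega\in\mathcal V'$ and $(\lambda e^\xi,t)\in\Lambda\times J$. We use the map given by \eqref{eq:return}, with $i=1$ if $\xi\ge0$ and $i=2$ if $\xi<0$. The new slope lies in $\Lambda$, and $[t'-\beta,t'+\beta]\subset J$.
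\end{proof}

We define $\mathcal O_{p,q}$ to be the interior of the set of pairs in $\Omega_{p,q}$ for which $A\times B$ has stable slopes of both signs. Applying Lemma \ref{lem:generic} twice, we see that $\mathcal O_{p,q}$ is dense in $\Omega_{p,q}$.

Let $(A,B)\in\mathcal O_{p,q}$. If the pair is commensurable, case (i) applies. Otherwise $\log|r_i|/\log|r_j'|$ is irrational for some $i$ and $j$. Then the quotients $r'/r$ of the diagonal maps
\begin{equation}\label{eq:dense}
f_i^{2a}\times(f_j')^{2b},\qquad a,b\ge1,
\end{equation}
are dense in $(0,\infty)$. Let $w\in E=A\times B$ and $\lambda_*\ne0$, and let $\lambda_0$ be a stable slope with the sign of $\lambda_*$. Choose compositions $f,f'$ of the generators such that $f(A)\times f'(B)$ lies in a given small neighborhood of $w$. Composing $f^2\times(f')^2$ on the right with a suitable map \eqref{eq:dense}, we can make $\lambda_*r'/r$ arbitrarily close to $\lambda_0$. Thus Lemma \ref{lem:zoom} applies, and the proposition holds with $U=\R\setminus\{0\}$. \qed

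\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\begin{proof}
We follow the reduction to vertical lines used in \cite{ST}. Let $U$ be as in Proposition \ref{prop:H}, and let $w\in E$ be a point where $D\Phi(w)$ is invertible. Since $U$ is dense in $\R$, the directions of the lines $D\Phi(w)(\ker\pi_\lambda)$, $\lambda\in U$, are dense among all directions.

The tangent direction of the arc is continuous and not constant, so it takes every value in some interval. Hence the arc has a point $\zeta=(\zeta_1,\zeta_2)$, not an endpoint, where the tangent is non-vertical and parallel to $D\Phi(w)(\ker\pi_\lambda)$ for some $\lambda\in U$. A subarc around $\zeta$ is the graph of a $\mathcal C^1$ function $\varphi$.

Write $\Phi=(\Phi_1,\Phi_2)$ and $\alpha_0=\Phi_1(w)+\zeta_1$. On a small neighborhood $I_0\times W$ of $(\alpha_0,w)$, define
\[
H(\alpha,v)=\Phi_2(v)+\varphi(\alpha-\Phi_1(v)).
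\]
The derivative of $H$ in $v$ at $(\alpha_0,w)$ is the non-zero functional $(-\varphi'(\zeta_1),1)\,D\Phi(w)$, whose kernel is $\ker\pi_\lambda$. Therefore $H_x\ne0$ and $H_y/H_x=\lambda$ at this point. By Proposition \ref{prop:H}, there are non-empty open intervals $I$ and $V$ with $V\subset H(\alpha,E\cap W)$ for all $\alpha\in I$. For $v\in E\cap W$,
\[
(\alpha,H(\alpha,v))=\Phi(v)+\big(\alpha-\Phi_1(v),\,\varphi(\alpha-\Phi_1(v))\big)\in\Phi(E)+\Gamma .
\]
Thus $I\times V\subset\Phi(E)+\Gamma$.
\end{proof}

\section{Proof of Corollaries \ref{cor:pinned} and \ref{cor:palis}}\label{sec:cor}

\subsection{Proof of Corollary \ref{cor:pinned}}

We use the following theorem of Shmerkin and Solomyak \cite[Theorem C]{SS}: \emph{if a planar self-similar set has Hausdorff dimension greater than one, then the directions in which its projection has zero length form a set of Hausdorff dimension zero.}

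\begin{proof}
Write $\mathbf t=(t_1,t_2)$, taking $\mathbf t=0$ in part (c). Let $E_*$ be the part of $E$ off the horizontal and vertical lines through $\mathbf t$, and put $\cR(x,y)=(y-t_2)/(x-t_1)$. The three parts correspond to the functions
\[
H=\|(x,y)-\mathbf t\|_\alpha,\qquad H=\cR,\qquad H=xy .
\]
At the points of $E_*$ we have $H_x\ne0$, and at $\alpha=\alpha_0$ the quotient $H_y/H_x$ equals
\[
\operatorname{sgn}(\cR)|\cR|^{\alpha_0-1},\qquad-1/\cR,\qquad1/\cR,
\]
respectively. By Proposition \ref{prop:H}, it suffices to find a point of $E_*$ where this quotient lies in $U$. This is immediate if $U=\R\setminus\{0\}$, so we may assume that we are in case (i) or (ii). Since $\dimH(\R\setminus U)<1$, it is enough to prove that $\dimH\cR(E_*)=1$. Results of this type are known (compare \cite{Ba}), and we give a short argument.

Let $E'$ be as in Section \ref{sec:sub}. As $\dimH E'>1$, some piece $g_v(E')$ is contained in a closed disc which avoids the two lines through $\mathbf t$. On this disc the map $(x,y)\mapsto(x,\cR(x,y))$ is bi-Lipschitz. Hence $\dimH\cR(g_v(E'))\ge\dimH E'-1>0$. The kernel of $D\cR(w)$ is the line of slope $\cR(w)$. By the theorem quoted above, there is $w\in g_v(E')$ such that $L=D\cR(w)$ satisfies $|L(E')|>0$.

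The sets $Lg_u(E')$, $|u|=n$, cover $L(E')$ and have diameter $O(\rho^n)$. So we can select $\gtrsim\rho^{-n}$ of them which are pairwise disjoint. The selected maps $g_u$ generate a self-similar set $E_n\subset E'$ with $\dimH E_n\ge1-O(1/n)$. If the codings of two points of $E_n$ first differ at the place $l$, then the distance between the points and the distance between their $L$-images are both comparable to $\rho^{nl}$, with constants depending on $n$. Thus $L$ is bi-Lipschitz on $E_n$, and it is so with the same constants on every homothetic copy of $E_n$. Since $D\cR$ is continuous, $\cR$ is bi-Lipschitz on any such copy which lies close enough to $w$. The set $E_*$ contains copies arbitrarily close to $w$, so $\dimH\cR(E_*)\ge\dimH E_n$. Letting $n\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of Corollary \ref{cor:palis}}

\begin{proof}
Fix a sign $\pm$ and a non-empty open set $\mathcal V\subset\Omega_{p,q}$. Let $\mathcal V'$ and $\Lambda\times J$ be given by Lemma \ref{lem:generic} for this sign. Choose an incommensurable pair in $\mathcal V'$. For this pair, one of the maps $g$ in \eqref{eq:dense} satisfies $\pm r'/r\in\Lambda^\circ$. The same inclusion holds for all nearby pairs. For these pairs, \eqref{eq:pull} and Lemma \ref{lem:flat} give
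\[
A\pm B\supset\pi_{\pm1}g(A\times B)\supset rJ+\pi_{\pm1}g(0),
\]
and the last set contains an interval. So for each sign the conclusion holds on an open dense set. We take the intersection of these two sets.
\end{proof}

\section{Proof of Theorem \ref{thm:polygon}}\label{sec:polygon}

\begin{proof}
By Lemma \ref{lem:measure} and Theorem \ref{thm:proj}, the set $E$ carries a measure whose projection has a continuous density for all directions outside a set $\Theta$ with $\dimH\Theta<1$. The density is positive on some interval, and this interval lies in the projection of $E$. This proves (a).

For (b), after a rotation of both sets and a translation of $\Gamma$, we may assume that the segment is $\{0\}\times[-2\delta,2\delta]$. Write $E$ as a finite union of compact sets of the form $E\cap(\R\times[y_0-\delta,y_0+\delta])$. By (a), the projection of one of them to the first axis contains an interval $V$, since a finite union of nowhere dense sets is nowhere dense. For the corresponding $y_0$ we have $V\times[y_0-\delta,y_0+\delta]\subset E+\Gamma$.
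\end{proof}

\end{document}
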